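\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{question}[subsection]{Question}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}
\numberwithin{equation}{subsection}

\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\bfE{\mathbf{E}}
\def\calO{\mathcal{O}}
\def\calR{\mathcal{R}}
\def\calX{\mathcal{X}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Char}{Char}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\cris}{\mathrm{cris}}
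\newcommand{\dR}{\mathrm{dR}}
\newcommand{\wild}{\mathrm{wild}}
\newcommand{\Matrix}[4]{{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}}

\begin{document}

\title{Rigidity of wild inertial types and $p$-adic limits of finite slope eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the action of wild inertia on the Weil--Deligne representation attached to a de Rham representation of a $p$-adic field is locally constant for the $p$-adic topology. No restriction is placed on the Hodge--Tate weights, the dimension, the coefficient field, or the prime $p$. It follows that the inertial types of de Rham limits of crystalline representations are exactly the tame ones. We apply the method to the question of Jochnowitz and Coleman--Stein on approximation by eigenforms of finite slope: a newform whose parameter at $p$ has no wild inertia invariants, for example any newform on $\Gamma_0(M)$ with $p^3\mid M$, admits no such approximation.
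\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime number $p$ and a finite extension $K$ of $\QQ_p$, and write $G_K\supset I_K\supset P_K$ for its absolute Galois group, inertia group, and wild inertia group. This paper is about $p$-adically convergent sequences of representations of $G_K$, or of modular forms, \emph{whose weights are allowed to go to infinity}.

\begin{question}\label{Q:main}
Which de Rham representations are $p$-adic limits of crystalline representations? Which newforms are $p$-adic limits of eigenforms of finite slope?
\end{question}

If the Hodge--Tate weights stay bounded, a limit of crystalline representations is crystalline. This was conjectured by Fontaine, and proved by Berger \cite{Be04} for unramified $K$ and by Liu \cite{Li07} in general. It fails for unbounded weights: if $\chi$ is the cyclotomic character, then $\chi^{p^i}$ converges to the Teichm\"uller lift of $\chi \bmod p$. The second half of Question~\ref{Q:main} goes back to Jochnowitz and was studied by Coleman and Stein \cite{CS04}, who found that some newforms of infinite slope are limits and some are not. We show that the ramification gained in the limit is always tame.

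\begin{definition}
Let $\rho: G_K\to \GL_n(\overline\QQ_p)$ be a de Rham representation. Its \emph{inertial type} $\tau(\rho)$ is the restriction to $I_K$ of the Weil--Deligne representation attached to $D_{\mathrm{pst}}(\rho)$; it has finite image. The \emph{wild type} $\tau^\wild(\rho)$ is the isomorphism class of $\tau(\rho)|_{P_K}$. An inertial type is \emph{tame} if it is trivial on $P_K$.
\end{definition}

\subsection{Main results}
For a rational number $\delta>0$, we write $\rho\equiv\rho' \bmod p^\delta$ if $\rho$ and $\rho'$ take values in $\GL_n(\overline\ZZ_p)$ and their matrix entries are congruent modulo $p^\delta\overline\ZZ_p$.

\begin{theorem}\label{T:rigidity}
Let $\rho_0: G_K\to\GL_n(\overline\ZZ_p)$ be any continuous representation and let $\delta \in \QQ_{>0}$. Let $\calX^\dR$ be the set of all de Rham representations $\rho\equiv\rho_0\bmod p^\delta$, with arbitrary Hodge--Tate weights.
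\begin{enumerate}
\item Only finitely many wild types occur in $\calX^\dR$.
\item There is an integer $m$ such that $\tau^\wild(\rho)=\tau^\wild(\rho')$ for all $\rho,\rho'\in\calX^\dR$ satisfying $\rho\equiv\rho'\bmod p^m$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:limits}
The following statements hold.
\begin{enumerate}
\item If de Rham representations $\rho_i$ converge uniformly to a de Rham representation $\rho$, then $\tau^\wild(\rho_i)=\tau^\wild(\rho)$ for all large $i$.
\item An inertial type is the type of some de Rham uniform limit of crystalline representations if and only if it is tame.
\item For every $n$ and every finite extension $E/\QQ_p$, there is an integer $m=m(K,E,n)$ such that any two de Rham representations $G_K\to\GL_n(\calO_E)$ that are congruent modulo $p^m$ have the same wild type. In particular, their Weil--Deligne representations have the same Swan conductor.
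\end{enumerate}
\end{corollary}

The Galois representation of an overconvergent eigenform is usually not de Rham. The next theorem allows for this.

\begin{theorem}\label{T:periods}
Let $\rho:G_K\to\GL_n(\overline\ZZ_p)$ be a de Rham representation with $\tau(\rho)^{P_K}=0$. Then there is an integer $m$ such that $D_\cris(\rho')=0$ for every continuous representation $\rho'\equiv\rho\bmod p^m$.
\end{theorem}

We call a newform $f$ \emph{approximable} if for every $m$ there is an overconvergent eigenform $f_m$ of finite slope over $\overline\QQ_p$ such that $a_\ell(f_m)\equiv a_\ell(f)\bmod p^m$ for almost all primes $\ell$. Both the weight and the tame level of $f_m$ may vary with $m$.

\begin{theorem}\label{T:modular}
Let $f$ be an approximable newform of weight $k\geq 2$ and level $\Gamma_1(Np^r)$, where $p\nmid N$. Then its local component at $p$ is a supercuspidal representation of depth zero, a tame twist of the Steinberg representation, or a principal series with at least one tame inducing character. In particular, if $p^c$ is the $p$-part of the conductor of the nebentypus of $f$, then
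\[
r\leq\max\{2,\,c+1\}.
\]
\end{theorem}

Here ``tame'' includes ``unramified''. For instance, no newform on $\Gamma_0(M)$ with $p^3\mid M$ is approximable.

\begin{remark}
We comment on the scope of these results.
\begin{enumerate}
\item Corollary~\ref{C:limits}\,(2) settles the first half of Question~\ref{Q:main} at the level of inertial types. We do \emph{not} determine which individual representations of tame type are limits, nor which of the newforms allowed by Theorem~\ref{T:modular} are approximable. We also do not make $m$ explicit.
\item In Theorem~\ref{T:rigidity} it is not enough to fix the residual representation, as the characters of $p$-power order show.
\item If $\tau(\rho)$ is not tame, then for large $m$ the representation $\rho\bmod p^m$ has a de Rham lift but no semistable lift, in any weight and over any coefficient field.
\end{enumerate}
\end{remark}

\subsection{Relation with earlier results}
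For $\ell$-adic representations with $\ell\neq p$, a congruence preserves the action of $P_K$, because $P_K$ is a pro-$p$ group. Corollary~\ref{C:limits}\,(3) is an analogue for $\ell=p$. When the Hodge--Tate weights are bounded, the whole inertial type is locally constant, by the work of Berger--Colmez \cite{BC08} and Kisin \cite{Ki08}. These results do not apply in our setting, since a small neighborhood of a de Rham point usually contains de Rham points of infinitely many weights.

Coleman and Stein \cite{CS04} proved that certain twists of finite slope eigenforms by powers of the Teichm\"uller character are approximable. In the other direction, they deduced from congruences of Hatada that the newform of weight $2$ and level $32$ is not a $2$-adic limit of finite slope eigenforms of tame level one. Theorem~\ref{T:modular} gives a local reason for this example, valid for every prime and every tame level. It contrasts with the density of finite slope points for the Zariski topology, discovered by Gouv\^ea and Mazur \cite{GM98}.

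\subsection{Idea of the proof}
Berger \cite{Be02} recovers $\tau(\rho)$ from a differential equation on an annulus, obtained by modifying the $(\varphi,\Gamma)$-module of $\rho$ along the zeros of $t$. This modification depends on the weights and does not vary continuously. It is invisible, however, at the generic point of a circle. An element $g\in P_K$ moves such a point only slightly, so we can move it back using the Taylor series of the connection. This turns the semilinear action of $g$ into a \emph{linear} operator $[g]$. The operator varies continuously with $\rho$, and at a de Rham point its eigenvalues are those of $g$ on $\tau(\rho)$. Frobenius allows us to use one circle for the whole family.

Conductors were related to the differential equation by Marmora \cite{Ma04}, and to radii of overconvergence by Colmez \cite{Co08b}. Using Taylor series to lift automorphisms to a module with connection is a classical device in crystalline theory; for its use on $p$-adic annuli, see Andr\'e--Di Vizio \cite{ADV04} and Pulita \cite{Pu08}.

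\subsection*{Roadmap of the paper}
In Section~\ref{Sec:Taylor} we define the operators $[g]$ and prove their formal properties. Section~\ref{Sec:families} sets up the family of differential modules and states what we need from $p$-adic Hodge theory. Theorems~\ref{T:rigidity} and~\ref{T:periods} are proved in Section~\ref{Sec:proof}, and the applications in Section~\ref{Sec:applications}. The appendix records two standard results on $p$-adic differential equations.

\subsection*{Notation}
\begin{enumerate}
\item The valuation $v$ on $\CC_p$ satisfies $v(p)=1$. The valuation of a matrix or a polynomial is the minimum of the valuations of its entries or coefficients.
\item All representations are continuous, and hence defined over a finite extension of $\QQ_p$. Fontaine's functors are covariant.
\item For a linear operator $a$ on a finite-dimensional space $M$, we put $\Char(a;M)=\det(X-a)$.
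\end{enumerate}

\section{Taylor operators on differential modules}\label{Sec:Taylor}

This section involves no Galois representations. We attach a linear operator to a semilinear automorphism of a differential module, and study its behavior under pullback and under perturbation.

\begin{notation}
For $s\in\QQ_{>0}$, let $F_s$ be the completion of $\CC_p(\pi)$ for the Gauss valuation $v(\sum a_i\pi^i)=\min_i(v(a_i)+is)$. We call $F=F_s$ a \emph{Gauss field}. A \emph{morphism} of Gauss fields is a $\CC_p$-algebra homomorphism preserving valuations. The derivation $d=d/d\pi$ satisfies
\begin{equation}\label{E:derivative bound}
v\big(\pi^kd^k(f)/k!\big)\geq v(f)\qquad\textrm{for all } f\in F \textrm{ and } k\geq 0.
\end{equation}

Let $c>0$ and let $h=\sum_k h_kz^k$ have coefficients in $F$, or in a finite-dimensional $F$-vector space with a chosen basis. Put $w_c(h)=\inf_k(v(h_k)+kc)$. We say that $h$ \emph{converges on $B_c$} if $v(h_k)+kc\to\infty$. One should think of $B_c$ as the disc $v(z)\geq c$.
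\end{notation}

\subsection{Taylor series}
A \emph{differential module} over $F$ is a finite-dimensional $F$-vector space $M$ with an additive map $\partial: M \to M$ such that $\partial(fm)=d(f)m+f\partial(m)$. Put
\[
T_M(m)=\sum_{k\geq0}\frac{\pi^k\partial^k(m)}{k!}\,z^k .
\]
The Leibniz rule gives $T_M(fm)=T_F(f)T_M(m)$. We say that $M$ \emph{converges on $B_c$} if every $T_M(m)$ does, and we let $\lambda(M)\geq 0$ be the infimum of such $c>0$. Thus $p^{-\lambda(M)}$ is the intrinsic generic radius of convergence of \cite[Chapter~9]{Ke10}.

Given a basis of $M$, let $G_k$ be the matrix expressing $\partial^k$ of the basis vectors, and put
\[
Y=\sum_{k\geq0}\frac{\pi^kG_k}{k!}\,z^k .
\]
By \eqref{E:derivative bound}, $M$ converges on $B_c$ if and only if $Y$ does. The recursion $G_{k+1}=d(G_k)+G_1G_k$ gives
\begin{equation}\label{E:trivial bound}
\lambda(M)\leq\max\{0,-v(\pi G_1)\}+\tfrac1{p-1}.
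\end{equation}

For a morphism $u:F\to F'$, the pullback $u^*M=F'\otimes_FM$ is a differential module through the rule $\partial(1\otimes m)=d(u\pi)\otimes\partial(m)$. We put
\[
h_u=T_{F'}(u\pi)/u\pi-1\ \in\ z\,\calO_{F'}[[z]].
\]
Note that $w_c(h_u)\geq c$ for every $c>0$.

\begin{lemma}\label{L:pullback}
If $M$ converges on $B_c$ and $c'>0$ satisfies $w_{c'}(h_u)\geq c$, then $u^*M$ converges on $B_{c'}$.
\end{lemma}
\begin{proof}
The chain rule gives an identity of formal power series
\begin{equation}\label{E:chain rule}
T_{u^*M}(1\otimes m)=\sum_{k\geq0}h_u^k\otimes\frac{\pi^k\partial^k(m)}{k!}.
\end{equation}
Each term on the right converges on $B_{c'}$, and by assumption the terms tend to zero for $w_{c'}$.
\end{proof}

\begin{definition}\label{D:bracket}
For an automorphism $g$ of the Gauss field $F$, put $z_g=g(\pi)/\pi-1$; note that $v(z_{g^{-1}})=v(z_g)$. Suppose that $M$ carries a $g$-semilinear bijection, also denoted by $g$, and that $M$ converges on $B_c$ for some $0<c\leq v(z_g)$. The \emph{Taylor operator} of $g$ is
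\[
[g]:M\longrightarrow M,\qquad m\longmapsto g\big(T_M(m)(z_{g^{-1}})\big).
\]
For a finite sum $a=\sum a_g\,g$ with $a_g\in\QQ$, we put $[a]=\sum a_g[g]$.
\end{definition}

\begin{lemma}\label{L:bracket}
Keep the notation of Definition~\ref{D:bracket}.
\begin{enumerate}
\item The map $[g]$ is $F$-linear. If $U_g$ is the matrix of $g$ in a basis, then the matrix of $[g]$ is $U_g\cdot g\big(Y(z_{g^{-1}})\big)$.
\item The formation of $[g]$ is compatible with subspaces stable under $\partial$ and $g$, and with the corresponding quotients. If $\partial m=0$, then $[g]m=gm$.
\item Let $u:F\to F'$ be a morphism with $w_{c'}(h_u)\geq c$ for some $c'>0$. Let $g'$ be an automorphism of $F'$ with $g'u=ug$ and $v(z_{g'})\geq c'$, acting on $u^*M$ by $g'\otimes g$. Then $[g']=1\otimes[g]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $T_F(f)(z_{g^{-1}})=g^{-1}(f)$, because both sides are continuous $\CC_p$-algebra homomorphisms in $f$ that agree on $\pi$. So $m\mapsto T_M(m)(z_{g^{-1}})$ is $g^{-1}$-semilinear, which gives (1). Part (2) is immediate from the definition.

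In (3), the operator $[g']$ is defined by Lemma~\ref{L:pullback}. The first identity of this proof, applied to $g'$ and $u\pi$, gives $h_u(z_{g'^{-1}})=u(z_{g^{-1}})$. Now evaluate \eqref{E:chain rule} at $z_{g'^{-1}}$ and apply $g'$.
\end{proof}

Pullback by Frobenius improves convergence.

\begin{lemma}\label{L:Frobenius}
Let $q>1$ be a power of $p$, and let $\varphi:F_s\to F_{s/q}$ be a morphism such that $v(\varphi(\pi)/\pi^q-1)\geq\frac12$. Let $M$ be a differential module over $F_s$.
\begin{enumerate}
\item We have $w_c(h_\varphi)\geq\min\{qc,\,c+\frac12\}$ for all $c>0$, and
\[
\lambda(\varphi^*M)\leq\max\big\{\lambda(M)/q,\ \lambda(M)-\tfrac12\big\}.
\]
\item If $\lambda(M)<\frac12$, then $\lambda(\varphi^*M)=\lambda(M)/q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $\varphi(\pi)=\pi^q(1+x)$. Then $1+h_\varphi=(1+z)^q\,T_{F_{s/q}}(1+x)/(1+x)$. By \eqref{E:derivative bound}, the series $h_\varphi-z^q$ has no constant term and its coefficients have valuation at least $\frac12$. This gives the first inequality, and the second follows from Lemma~\ref{L:pullback}.

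(2) By Proposition~\ref{P:antecedent}\,(1), we may replace $\varphi$ by the morphism $\pi\mapsto\pi^q$. Then apply Proposition~\ref{P:antecedent}\,(2) repeatedly.
\end{proof}

In the next lemma, a matrix $G_1\in\mathrm M_n(F)$ is identified with the differential module $(F^n,d+G_1)$.

\begin{lemma}\label{L:continuity}
Fix $F=F_s$, $n$, and $c>0$, and measure $Y$ by $w_c$.
\begin{enumerate}
\item On any bounded set of matrices $G_1$ with $\lambda=0$, the map $G_1\mapsto Y$ is bounded and uniformly continuous.
\item Suppose that $G_1$ has $\lambda=0$. Then for every $G_1'\in \mathrm M_n(F)$ close enough to $G_1$, the corresponding series $Y'$ converges on $B_c$, and $Y'\to Y$ as $G_1'\to G_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $G_k$ is a noncommutative polynomial in $G_1$ and its derivatives, so it is bounded and uniformly continuous on bounded sets. It therefore suffices to bound the tail of $Y$ uniformly. For (1), this is done by Proposition~\ref{P:Dwork-Robba}.

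For (2), write $v(\partial^k)$ for the operator valuation of $\partial^k$ on $F^n$. The Leibniz rule, \eqref{E:derivative bound}, and the condition $\lambda=0$ give $v(\partial^k)\geq v(k!)-ks-o(k)$. Put $b=\frac1{p-1}-s-\frac c2$. Then $v(\partial^N)>Nb$ for some $N\geq1$. The same inequality holds for $\partial'=d+G_1'$ when $G_1'$ is close to $G_1$. By submultiplicativity, $v(\partial'^k)\geq kb-C$ with $C$ independent of $k$ and of $G_1'$. Since $v(k!)\leq \frac k{p-1}$, we get $v(\pi^kG'_k/k!)+kc\geq\frac{kc}2-C$.
\end{proof}

We end the section with a discreteness statement.

\begin{lemma}\label{L:discrete}
Let $Q,Q'\in\CC_p[X]$ be monic polynomials of degree $n$ whose roots are $p$-power roots of unity. If $v(Q-Q')>\frac n{p-1}$, then $Q=Q'$.
\end{lemma}
\begin{proof}
Choose $c>\frac1{p-1}$ with $nc<v(Q-Q')$. For a $p$-power root of unity $\zeta$, we have
\[
w_c\big(Q(\zeta+z)\big)\leq nc<w_c\big((Q-Q')(\zeta+z)\big).
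\]
So $Q$ and $Q'$ have the same number of roots in the disc $v(X-\zeta)\geq c$. The only $p$-power root of unity in this disc is $\zeta$.
\end{proof}

\section{The differential modules of a family of Galois representations}\label{Sec:families}

In this section, we attach a differential module over a Gauss field to each representation near $\rho_0$. Apart from Lemma~\ref{L:small displacement}, the material is recalled from the literature.

\subsection{Recollection of the Robba ring}
We refer to \cite[\S\S\,1--2]{Be02} and \cite[\S\,7]{Co08a} for the following. Let $L/K$ be a finite Galois extension. Put $L_\infty=L(\mu_{p^\infty})$, $H_L=\Gal(\overline K/L_\infty)$, and $\Gamma_L=\Gal(L_\infty/L)$. Let $\FF_q$ be the residue field of $L_\infty$, and put $L_0'=W(\FF_q)[1/p]\subset\CC_p$. The group $H_L$ is the absolute Galois group of the field of norms $\bfE_L=\FF_q((\bar\pi))$, with inertia group $I_K\cap H_L$ and wild inertia group $P_K\cap H_L$.

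The ring $\calR_L=\mathbf B^\dagger_{\rig,L}$ is the union of the rings $\calR_L^r$ of Laurent series over $L_0'$ in a variable $\pi$ that converge for $0<v(\pi)\leq r$. Its subring $\calR_L^{\mathrm{int}}$ of series with integral coefficients reduces to $\bfE_L$ modulo $p$. The ring $\calR_L$ contains Fontaine's element $t$, and carries commuting actions of $\Gal(L_\infty/K)$ and of the absolute Frobenius, lifting those on $\bfE_L$. For small $r$, the Galois action on $\calR_L^r$ is continuous and preserves the Gauss valuations $v_s$ for $s\leq r$.

\emph{We write $\varphi$ for the power of the absolute Frobenius that lifts $x\mapsto x^q$.} Both $\varphi$ and $I_K$ act $L_0'$-linearly.

\begin{lemma}\label{L:small displacement}
For all sufficiently small $s$, we have
\[
v_s\big(\varphi(\pi)/\pi^q-1\big)\geq\tfrac12\qquad\textrm{and}\qquad v_s\big(g(\pi)/\pi-1\big)\geq s\quad\textrm{for all }g\in P_K .
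\]
\end{lemma}
\begin{proof}
Any given element of $p\calR_L^{\mathrm{int}}$ has $v_s\geq\frac12$ for small $s$. This proves the first inequality.

The map $g\mapsto g(\bar\pi)/\bar\pi\bmod\bar\pi$ is a continuous homomorphism $I_K\to\FF_q^\times$, so it is trivial on $P_K$. Hence for $g\in P_K$ we have
\[
g(\pi)/\pi-1\in\pi W(\FF_q)[[\pi]]+p\calR_L^{\mathrm{int}},
\]
and the second inequality holds for this $g$ once $s$ is small. The image of $P_K$ in the $p$-adic Lie group $\Gal(L_\infty/K)$ is topologically finitely generated. For fixed small $s$, the elements satisfying $v_s(g(\pi)-\pi)\geq2s$ form a closed subgroup. So one bound on $s$ works for all $g$.
\end{proof}

For such $s$, substitution in $\pi$ defines a morphism $\varphi:F_s\to F_{s/q}$ and an action of $P_K$ on $F_s$. They commute, and they extend the actions on $\calR_L^s\subset F_s$.

\subsection{The family}\label{S:family}
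Fix $\rho_0$ and $\delta$ as in Theorem~\ref{T:rigidity}, and let $\calX$ be the set of \emph{all} representations $\rho\equiv\rho_0\bmod p^\delta$. Choose a finite extension of $\QQ_p$, with ring of integers $\calO$, over which $\rho_0$ is defined and which contains an element $\varpi$ of valuation $\delta$. The framed deformation ring $R$ of $\bar\rho_0$ is a quotient of $\calO[[x_1,\dots,x_j]]$, where each $x_i$ maps to an entry of $\rho^{\mathrm{univ}}(g_i)-\rho_0(g_i)$ for some $g_i\in G_K$. Let $A_0$ be the $p$-torsion-free quotient of
\[
R\otimes_{\calO[[x_1,\dots,x_j]]}\calO\langle x_1/\varpi,\dots,x_j/\varpi\rangle,
\]
and let $A$ be the affinoid algebra $A_0[1/p]$. We obtain $\rho_A:G_K\to\GL_n(A_0)$. Every $\rho\in\calX$ is the specialization of $\rho_A$ along a homomorphism $A_0\to\overline\ZZ_p$. If $\rho\equiv\rho'\bmod p^m$, the two homomorphisms agree modulo $p^{m-\delta}$.

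Call $L$ \emph{large} if it is finite Galois over $K$ and $\rho_A|_{G_L}$ is trivial modulo $12p$. We use the following results of Berger--Colmez \cite[Proposition~4.2.8 and Th\'eor\`eme~4.2.9]{BC08}; see also \cite[\S\,2.2]{KPX14}. For $L$ large and $r$ small, there is a free module $D^r$ of rank $n$ over $A\widehat\otimes_{\QQ_p}\calR_L^r$, with a continuous semilinear action of $\Gal(L_\infty/K)$, such that:
\begin{itemize}
\item for every $\rho\in\calX$, the specialization $D^r(\rho)$ satisfies $\calR_L\otimes_{\calR_L^r}D^r(\rho)=D^\dagger_{\rig,L}(\rho)$, and Frobenius induces an isomorphism $\varphi^*D^r(\rho)\cong\calR_L^{r/q}\otimes_{\calR_L^r} D^r(\rho)$;
\item differentiating the action of $\Gamma_L$ gives an operator $\nabla$ on $D^r$ that commutes with Frobenius and with the Galois action, and that lies over the derivation $\nabla(\pi)\cdot d$ of $\calR_L^r$, where $\nabla(\pi)\neq0$.
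\end{itemize}

\begin{notation}\label{N:Ms}
For each large $L$, fix a rational number $r=r_L\leq\frac12$ for which the statements above hold and Lemma~\ref{L:small displacement} holds for all $s\leq r_L$. Fix also a basis of $D^r$. For $\rho\in\calX$ and rational $s\leq r_L$, the specialization map and the inclusion $L_0'\subset\CC_p$ give a homomorphism $A\widehat\otimes\calR_L^r\to F_s$. Put
\[
M_{L,s}(\rho)=F_s\otimes D^r,\qquad\partial=\nabla(\pi)^{-1}\nabla .
\]
This is a differential module of dimension $n$ over $F_s$ with a semilinear action of $P_K$. We drop $L$ from the notation when it is fixed. The construction has three properties.
\begin{itemize}
\item[(a)] For fixed $L$ and $s$, the matrices $G_1(\rho)$ of $\partial$ and $U_g(\rho)$ of $g\in P_K$ are bounded and uniformly continuous functions of $\rho\in\calX$, uniformly in $g$. Indeed, they are specializations of a compact set of matrices over $A\widehat\otimes\calR_L^r$.
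\item[(b)] We have $M_{L,s/q}(\rho)\cong\varphi^*M_{L,s}(\rho)$, compatibly with $\partial$ and $P_K$.
\item[(c)] Let $L'\supseteq L$ be large, and let $e$ be the ramification index of $\bfE_{L'}/\bfE_L$. For small $s$, the inclusion $\calR_L\subseteq\calR_{L'}$ induces a $P_K$-equivariant morphism $u:F_s\to F_{s/e}$, and $M_{L',s/e}(\rho)\cong u^*M_{L,s}(\rho)$, compatibly with $\partial$ and $P_K$.
\end{itemize}

For $\rho\in\calX^\dR$, let $\beta_L(\rho)$ be the highest upper ramification break of $\tau(\rho)|_{I_K\cap H_L}$, viewed as a representation of the inertia group of $\bfE_L$. So $\beta_L(\rho)=0$ if and only if $P_K\cap H_L$ acts trivially on $\tau(\rho)$.
\end{notation}

\begin{proposition}\label{P:Berger}
Let $\rho\in\calX^\dR$ and let $L$ be large. For all sufficiently small $s$, depending on $\rho$, the following hold.
\begin{enumerate}
\item We have $\lambda(M_{L,s}(\rho))=\beta_L(\rho)\,s$.
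\item If $\rho|_{G_L}$ is semistable, then $M_{L,s}(\rho)$ has a filtration by subspaces stable under $\partial$ and $P_K$, whose associated graded space is $F_s\otimes_{\overline\QQ_p}\tau(\rho)$ with $\partial=d\otimes1$ and the diagonal action of $P_K$.
\end{enumerate}
\end{proposition}
\begin{proof}
Both statements are known; we explain how they follow from the references. Since $t\neq0$ in $F_s$, the module $M_{L,s}(\rho)$ depends only on $D^\dagger_{\rig,L}(\rho)[1/t]$ for small $s$.

(1) By \cite[\S\,5]{Be02}, this module equals $N_\dR(\rho)[1/t]$ for a quasi-unipotent differential module $N_\dR(\rho)$ over the Robba ring. The inertia group of $\bfE_L$ acts on its solutions through $\tau(\rho)$; see \cite{Be08} or \cite{Ma04}. The theorem of Matsuda, Tsuzuki, and Crew \cite[Theorem~5.23]{Ke05} says that a quasi-unipotent module whose monodromy has highest break $\beta$ has intrinsic generic radius $p^{-\beta s}$ at $v(\pi)=s$ for small $s$.

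(2) Let $L_0$ be the maximal unramified subfield of $L$. By \cite[Th\'eor\`eme~3.6 and Proposition~3.7]{Be02}, there is a $G_K$-equivariant isomorphism
\[
D^\dagger_{\rig,L}(\rho)[1/t]\cong\big(\mathbf B^\dagger_{\log,L}[1/t]\otimes_{L_0}D_{\mathrm{st},L}(\rho)\big)^{N=0}.
\]
The right side is an exact functor of $D_{\mathrm{st},L}(\rho)$. Filtering the latter by the kernels of the powers of $N$ gives a filtration with associated graded module $\calR_L[1/t]\otimes_{L_0}\mathrm{gr}\,D_{\mathrm{st},L}(\rho)$. The group $\Gamma_L$ acts trivially on $D_{\mathrm{st},L}(\rho)$, so $\nabla$ kills it. Now base change to $F_s$.
\end{proof}

\section{Rigidity of the wild type}\label{Sec:proof}

We keep the notation of Section~\ref{Sec:families}. The proof of the main theorems has three steps:
\begin{itemize}
\item we show that Proposition~\ref{P:Berger}\,(1) holds at a radius independent of $\rho$;
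\item we find one field $L$ for which all the breaks $\beta_L(\rho)$ vanish;
\item we compute the eigenvalues of the Taylor operators for this field and this radius.
\end{itemize}

\begin{proposition}\label{P:uniform radius}
For each large $L$ there is $s_L\leq r_L$ such that, for all $\rho\in\calX^\dR$,
\[
\beta_L(\rho)\,s_L=\lambda\big(M_{L,s_L}(\rho)\big)<\tfrac12 .
\]
\end{proposition}
\begin{proof}
Put $\lambda_k(\rho)=\lambda(M_{r_L/q^k}(\rho))$. By Notation~\ref{N:Ms}\,(a) and \eqref{E:trivial bound}, $\lambda_0$ is bounded on $\calX$. By Notation~\ref{N:Ms}\,(b) and Lemma~\ref{L:Frobenius}\,(1), the sequence $\lambda_k(\rho)$ is nonincreasing, and it drops by at least $\frac14$ at each step where $\lambda_k(\rho)\geq\frac12$. So there is $k_0$, independent of $\rho$, with $\lambda_{k_0}(\rho)<\frac12$. Put $s_L=r_L/q^{k_0}$.

By Lemma~\ref{L:Frobenius}\,(2), the number $q^k\lambda_k(\rho)$ is independent of $k\geq k_0$. By Proposition~\ref{P:Berger}\,(1), it equals $\beta_L(\rho)r_L$ for large $k$. The claim follows.
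\end{proof}

\begin{proposition}\label{P:uniform field}
There is a large $L$ such that $\beta_L(\rho)=0$ for all $\rho\in\calX^\dR$.
\end{proposition}
\begin{proof}
Fix a large $L_1$. By Proposition~\ref{P:uniform radius}, the breaks $\beta_{L_1}(\rho)$ are bounded on $\calX^\dR$.

Every irreducible smooth representation of the Weil group of $K$ is an unramified twist of one with finite image. So $\tau(\rho)$ extends to an $n$-dimensional representation $\sigma(\rho)$ of $G_K$ with finite image. By Jordan's theorem, this image has an abelian subgroup of index bounded in terms of $n$. The field $K$ has finitely many extensions of each degree. Hence there is a large $L_2\supseteq L_1$ such that every $\sigma(\rho)|_{G_{L_2}}$ is a sum of characters.

Restrict these characters to $H_{L_2}$. The upper ramification filtrations for $\bfE_{L_1}$ and $\bfE_{L_2}$ are related by a fixed Herbrand function, so we obtain characters of $\bfE_{L_2}^\times$ of bounded conductor. Since $\bfE_{L_2}$ has finite residue field, their restrictions to inertia factor through one finite quotient of $I_K\cap H_{L_2}$. The kernel of this quotient is open, so it contains $I_K\cap H_L$ for some large $L\supseteq L_2$.
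\end{proof}

\emph{For the rest of this section, we fix this $L$ and put $s=s_L$.} Thus $\lambda(M_s(\rho))=0$ for every $\rho\in\calX^\dR$.

\begin{proposition}\label{P:eigenvalues}
Let $a\in\QQ[P_K]$.
\begin{enumerate}
\item Suppose that $\rho\in\calX$ and that $M_s(\rho)$ converges on $B_s$. Then $[a]$ is defined on $M_{s/q^k}(\rho)$ for every $k\geq0$, and it is the base change along $\varphi^k$ of $[a]$ on $M_s(\rho)$.
\item If $\rho\in\calX^\dR$, then
\[
\Char\big([a];M_s(\rho)\big)=\Char\big(a;\tau(\rho)\big).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $s'=s/q^k$. By Lemma~\ref{L:small displacement}, we have $v(z_g)\geq s'$ in $F_{s'}$ for all $g\in P_K$. Since $s'\leq\frac12$, Lemma~\ref{L:Frobenius}\,(1) gives $w_{s'/q}(h_\varphi)\geq s'$ for the morphism $\varphi:F_{s'}\to F_{s'/q}$. The claim now follows by induction on $k$ from Notation~\ref{N:Ms}\,(b), Lemma~\ref{L:pullback}, and Lemma~\ref{L:bracket}\,(3).

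(2) Choose a large $L'\supseteq L$ over which $\rho$ is semistable. Take $s'=s/q^k$ so small that Notation~\ref{N:Ms}\,(c) applies at $s'$, and that Proposition~\ref{P:Berger}\,(2) applies to $M'=M_{L',s'/e}(\rho)$. We have $\lambda(M_{L,s'}(\rho))=0$ by Lemma~\ref{L:Frobenius}. So Lemma~\ref{L:bracket}\,(3) applies to $u$ with $c=c'=s'/e$. Together with (1), it shows that $\Char([a];M')$ is the image of $\Char([a];M_s(\rho))$ under $u\circ\varphi^k$.

On the other hand, Lemma~\ref{L:bracket}\,(2) shows that $[a]$ preserves the filtration of Proposition~\ref{P:Berger}\,(2), and acts on the associated graded space as $1\otimes a$. Hence $\Char([a];M')=\Char(a;\tau(\rho))$, which lies in $\CC_p[X]$. Since $u\circ\varphi^k$ is injective and $\CC_p$-linear, (2) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{T:rigidity}}
For $\rho\in\calX^\dR$ and $g\in P_K$, let $Y_\rho$ be the Taylor matrix of $M_s(\rho)$. By Lemma~\ref{L:bracket}\,(1), the matrix of $[g]$ is
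\begin{equation}\label{E:matrix}
U_g(\rho)\cdot g\big(Y_\rho(z_{g^{-1}})\big),\qquad\textrm{where } v(z_{g^{-1}})\geq s .
\end{equation}
By Notation~\ref{N:Ms}\,(a) and Lemma~\ref{L:continuity}\,(1), the map $\rho\mapsto Y_\rho$ is bounded and uniformly continuous on $\calX^\dR$ for $w_s$. Since $g$ is an isometry of $F_s$, the matrix \eqref{E:matrix} is bounded and uniformly continuous in $\rho$, uniformly in $g$. The same then holds for its characteristic polynomial, which is $\Char(g;\tau(\rho))$ by Proposition~\ref{P:eigenvalues}\,(2). So there is an $m$ such that
\[
v\big(\Char(g;\tau(\rho))-\Char(g;\tau(\rho'))\big)>\tfrac n{p-1}
\]
for all $g\in P_K$ and all $\rho,\rho'\in\calX^\dR$ congruent modulo $p^m$. The roots of these polynomials are $p$-power roots of unity, so the polynomials are equal by Lemma~\ref{L:discrete}. Thus $\tau(\rho)$ and $\tau(\rho')$ have the same character on $P_K$. This proves (2).

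For (1), let the image of $g$ in $\Gal(L_\infty/K)$ tend to $1$. Then $z_{g^{-1}}\to0$, and $U_g(\rho)\to1$ uniformly in $\rho$. As $w_s(Y_\rho)$ is bounded below, the matrix \eqref{E:matrix} tends to the identity uniformly on $\calX^\dR$. By Lemma~\ref{L:discrete}, there is an open normal subgroup of $P_K$ whose elements have characteristic polynomial $(X-1)^n$ on every $\tau(\rho)$. These elements act with finite order, hence trivially. A finite group has only finitely many isomorphism classes of $n$-dimensional representations, and (1) follows. \hfill$\Box$

\subsection{Proof of Theorem~\ref{T:periods}}
Apply the constructions above with $\rho_0=\rho$ and $\delta=1$. Let $a\in\QQ[P_K]$ be the average of a set of coset representatives for the kernel of $\tau(\rho)|_{P_K}$. Then $a$ acts on $\tau(\rho)$ as the projector onto $\tau(\rho)^{P_K}=0$. By Proposition~\ref{P:eigenvalues}\,(2), $\Char([a];M_s(\rho))=X^n$.

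By Notation~\ref{N:Ms}\,(a), Lemma~\ref{L:continuity}\,(2), and \eqref{E:matrix}, there is an $m\geq 1$ with the following property: if $\rho'\equiv\rho\bmod p^m$, then $M_s(\rho')$ converges on $B_s$ and
\[
v\big(\Char([a];M_s(\rho'))-X^n\big)>0 .
\]
For such $\rho'$, Proposition~\ref{P:eigenvalues}\,(1) shows that $1$ is not an eigenvalue of $[a]$ on $M_{s/q^k}(\rho')$ for any $k$.

Suppose that $D_\cris(\rho')\neq0$. Regard $\rho'$ as a representation over a finite extension $E'$ of $\QQ_p$ containing $L_0'$. By \cite[Th\'eor\`eme~3.6]{Be02}, there is a nonzero element $x\in D^\dagger_{\rig,L}(\rho')[1/t]$ fixed by $G_K$. The ring $E'\otimes_{\QQ_p}\calR_L$ is a product of Robba rings over $E'$, indexed by the embeddings $L_0'\to E'$, and the absolute Frobenius permutes the factors cyclically. After applying a power of the absolute Frobenius, we may assume that $x$ has nonzero component at the inclusion $L_0'\subset E'$.

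For large $k$, the element $x$ then defines a nonzero vector of $M_{s/q^k}(\rho')$. This vector is fixed by $P_K$, and it is killed by $\partial$ because $x$ is fixed by $\Gamma_L$. By Lemma~\ref{L:bracket}\,(2), it is fixed by $[a]$. This is a contradiction. \hfill$\Box$

\section{Limits of crystalline representations and of eigenforms}\label{Sec:applications}

In this section, we deduce the remaining statements of the introduction. We first show that the tame part of the inertial type has no rigidity.

\begin{lemma}\label{L:tame}
Every tame inertial type is the type of a representation with finite image that is a uniform limit of crystalline representations.
\end{lemma}
\begin{proof}
Let $K'/K$ be a finite unramified extension with residue field of order $q'$. Let $\chi:G_{K'}\to\calO_{K'}^\times$ be a Lubin--Tate character, and let $\omega$ be the Teichm\"uller lift of its reduction. Then $\omega|_{I_K}$ is a fundamental character. Since an inertial type extends to the Weil group, a tame one is a direct sum of restrictions to $I_K$ of representations $\Ind_{G_{K'}}^{G_K}\omega^j$, for various $K'$ and $j$.

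The representations $\Ind_{G_{K'}}^{G_K}\chi^{jq'^i}$ are crystalline, because $\chi$ is crystalline and $K'/K$ is unramified. They converge uniformly to $\Ind_{G_{K'}}^{G_K}\omega^j$ as $i\to\infty$.
\end{proof}

\subsection{Proof of Corollary~\ref{C:limits}}
For (1), conjugate all the representations by one matrix so that $\rho$ is integral, and apply Theorem~\ref{T:rigidity}\,(2) with $\rho_0=\rho$. Part (2) follows from (1) and Lemma~\ref{L:tame}. For (3), note that there are finitely many continuous homomorphisms $G_K\to\GL_n(\calO_E/p)$. So all representations into $\GL_n(\calO_E)$ are covered by finitely many choices of $\rho_0$ with $\delta=1$, and we take the largest of the resulting integers $m$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{T:modular}}
Let $\rho$ and $\rho_m$ be the two-dimensional representations of $G_\QQ$ attached to $f$ and $f_m$. By the Chebotarev density theorem, $\operatorname{tr}\rho_m\equiv\operatorname{tr}\rho\bmod p^m$ on $G_\QQ$.

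We first pass from traces to matrices, by the usual argument with pseudo-representations. Choose bases in which a complex conjugation $\iota$ acts by $\Matrix100{-1}$, and write $\rho=\Matrix\alpha\beta\gamma\eta$ and $\rho_m=\Matrix{\alpha_m}{\beta_m}{\gamma_m}{\eta_m}$. We have
\begin{gather*}
2\alpha(g)=\operatorname{tr}\rho(g)+\operatorname{tr}\rho(\iota g),\qquad 2\eta(g)=\operatorname{tr}\rho(g)-\operatorname{tr}\rho(\iota g),\\
\beta(g)\gamma(h)=\alpha(gh)-\alpha(g)\alpha(h),
\end{gather*}
and likewise for $\rho_m$. So $\alpha_m$, $\eta_m$, and the products $\beta_m(g)\gamma_m(h)$ converge uniformly. Since $\rho$ is irreducible, we have $\beta(g_0)\gamma(h_0)\neq0$ for some $g_0$ and $h_0$. After conjugating by diagonal matrices, we may assume that $\beta(g_0)=\beta_m(g_0)=1$ for all large $m$. Taking $g=g_0$ shows that $\gamma_m\to\gamma$ uniformly, and then taking $h=h_0$ shows that $\beta_m\to\beta$ uniformly. After one further conjugation common to all the representations, $\rho$ is integral and $\rho_m\to\rho$ uniformly.

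By a theorem of Kisin \cite[Theorem~6.3]{Ki03} (see also \cite[\S\,6.4]{KPX14}), the Galois representation of an overconvergent eigenform of finite slope has a nonzero crystalline period at $p$. Replacing all the representations by their duals if the normalization requires it, we thus have $D_\cris(\rho_m|_{G_{\QQ_p}})\neq0$ for every $m$. Theorem~\ref{T:periods} now shows that $\tau=\tau(\rho|_{G_{\QQ_p}})$ has nonzero invariants under wild inertia.

By Saito \cite{Sa97}, $\tau$ is, up to duality, the restriction to inertia of the Langlands parameter of $f$ at $p$. There are three cases.
\begin{itemize}
\item In the supercuspidal case, the invariants form a nonzero subrepresentation of an irreducible representation of the Weil group. So the parameter is tame, and $r=2$.
\item In the case of a twist of the Steinberg representation, the twisting character is tame, and $r\leq2$.
\item In the principal series case, one inducing character is tame. If both are tame, then $r\leq2$. Otherwise the second character has conductor $p^c$, and $r\leq c+1$.
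\end{itemize}
This proves the theorem. \hfill$\Box$

\begin{example}
The newforms of weight $2$ on $\Gamma_0(27)$ and $\Gamma_0(32)$ are not approximable for $p=3$ and $p=2$, respectively, even if the tame level is allowed to vary. The same holds for the newform of weight $4$ on $\Gamma_0(8)$ and $p=2$.
\end{example}

\appendix
\section{Two facts on $p$-adic differential equations}

We state, in the notation of Section~\ref{Sec:Taylor}, the two results on radii of convergence used there. Let $M$ be a differential module of dimension $n$ over $F=F_s$.

\begin{proposition}\label{P:antecedent}
Pullbacks of $M$ have the following properties.
\begin{enumerate}
\item If $u,u':F\to F'$ are morphisms of Gauss fields and $x=u\pi/u'\pi-1$ satisfies $v(x)>\lambda(M)$, then $u^*M\cong u'^*M$ as differential modules.
\item Let $\varphi_0:F_s\to F_{s/p}$ be given by $\pi\mapsto\pi^p$. If $\lambda(M)<\frac p{p-1}$, then $\lambda(\varphi_0^*M)=\lambda(M)/p$.
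\end{enumerate}
\end{proposition}
\begin{proof}
The isomorphism in (1) is the Taylor isomorphism $1\otimes m\mapsto\sum_kx^k\otimes\pi^k\partial^k(m)/k!$; see the proof of \cite[Proposition~17.3.1]{Ke10}. Part (2) belongs to the theory of Frobenius antecedents of Christol and Dwork; see \cite[\S\,10.4]{Ke10}.
\end{proof}

\begin{proposition}\label{P:Dwork-Robba}
There is a constant $C_n$, depending only on $n$ and $p$, such that if $\lambda(M)=0$, then in any basis and for all $k\geq1$,
\[
v\Big(\frac{\pi^kG_k}{k!}\Big)\ \geq\ \min_{0\leq i<n}v(\pi^iG_i)-(n-1)\frac{\ln k}{\ln p}-C_n .
\]
\end{proposition}
\begin{proof}
This is the effective bound of Dwork and Robba \cite{DR80}, applied on the generic disc. For the version for systems, see \cite[Chapter~IV, \S\,3]{DGS94}.
\end{proof}

\end{document}
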